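\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}

\title[Isoperimetric regions for power densities]{Isoperimetric regions for power densities and symmetry in the Caffarelli--Kohn--Nirenberg inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the isoperimetric problem in $\R^N$ with perimeter density $|x|^k$ and volume density $|x|^l$, where $k-1<l<Nk/(N-1)$. We show that, in every dimension, centred balls are isoperimetric exactly when they are stable. This proves a conjecture of Alvino, Brock, Chiacchio, Mercaldo and Posteraro, and it gives the sharp range of radial symmetry for the extremals of the $L^p$ Caffarelli--Kohn--Nirenberg inequalities for every $p>1$. The proof combines a weighted identity with a Lyapunov function for the profile curve.

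In dimension two we determine all the minimizers, including the non-radial ones. The oscillating profiles are geodesics of a conformal metric depending on a real parameter, and we prove that their period is strictly monotone. This settles the conjecture of D\'iaz, Harman, Howe and Thompson on sectors with density.
\end{abstract}

\maketitle

\section{Introduction}

For $E\subset\R^N$, $N\ge2$, with reduced boundary $\partial^*E$, put
\[
V_l(E)=\int_E|x|^l\,dx,\qquad P_k(E)=\int_{\partial^*E}|x|^k\,d\mathcal H^{N-1},\qquad l>-N .
\]
A set of finite positive volume is \emph{isoperimetric} if it has the least $P_k$ among the sets with the same $V_l$. Balls centred at the origin are isoperimetric for $l\le k-1$, while the infimum is zero for $l>Nk/(N-1)$; see \cite{ABCMP}. We consider the intermediate range
\begin{equation}\label{eq:range}
k-1<l<\frac{N}{N-1}\,k ,
\end{equation}
in which centred balls have nonnegative second variation if and only if
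\begin{equation}\label{eq:stable}
(l+1-k)(k+N-1)\le N-1 .
\end{equation}

Alvino, Brock, Chiacchio, Mercaldo and Posteraro \cite{ABCMP} conjectured that \eqref{eq:stable} is enough for centred balls to be isoperimetric. They proved this for $k\le0$, and in a strictly smaller range for $k>0$. McGillivray \cite{McG} proved the conjecture for $N=2$. To our knowledge it has remained open for every $N\ge3$.

Our approach has parallels in the work of Montaldo, Oniciuc, Ratto and Siffert \cite{MORS} on biconservative hypersurfaces. There the symmetry group enters the profile equation only through the orbit volume, whose exponents can be treated as real parameters. The profiles become conformal geodesics, possibly belonging to a fractional dimension. They are controlled by a weighted identity, by a Lyapunov function and, in the integrable case, by the monotonicity of Otsuki's period.

Similar structures appear in the range \eqref{eq:range}. Here the fractional dimension is $n=(l+N)/(l+1-k)>N$. Keeping $n$ fixed, we transfer the problem to the case of equality in \eqref{eq:stable}, where a cancellation produces both a weighted identity and a Lyapunov function. In the plane we obtain conformal geodesics and a period function. The identities and the monotonicity theorem which we need differ from those of \cite{MORS}, and are proved below.

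\subsection*{Main results}

\begin{theorem}[Stable centred balls are isoperimetric]\label{thm:A}
Let $N\ge2$ and assume \eqref{eq:range}. Centred balls are isoperimetric if and only if \eqref{eq:stable} holds. In that case they are the only isoperimetric sets, up to null sets.
\end{theorem}

The proof uses the sphere $\Sph^{N-1}$ only through its isoperimetric profile. Thus it also gives the following inequality.

\begin{corollary}\label{cor:Ricci}
Let $M$ be a closed connected Riemannian manifold of dimension $m\ge2$ with $\operatorname{Ric}\ge m-1$, endowed with its normalized volume. If $1<q<(m+1)/m$, then every smooth positive function $f$ satisfies
\[
\|f\|_{L^q(M)}\le\int_M\sqrt{f^2+\frac{q-1}{m}\,|\nabla f|^2}.
\]
The constant $(q-1)/m$ is optimal on $\Sph^m$.
\end{corollary}

\subsection*{The Caffarelli--Kohn--Nirenberg inequalities}

Let $1<p<q$ with $(N-p)q<Np$, let $p'=p/(p-1)$, and let $\Lambda>0$. By \cite{CKN} there is a largest constant $S>0$ such that
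\begin{equation}\label{eq:CKN}
\int_{\R^N}|x|^{p\Lambda+p-N}|\nabla u|^p\,dx\ \ge\ S\Bigl(\int_{\R^N}|x|^{q\Lambda-N}|u|^q\,dx\Bigr)^{p/q}
\end{equation}
on the completion $\mathcal D$ of $C_c^\infty(\R^N\setminus\{0\})$ in the norm defined by the left-hand side.

\begin{theorem}[Sharp range of symmetry]\label{thm:B}
Let $N\ge2$ and
\begin{equation}\label{eq:FS}
\Lambda^2\le(N-1)\Bigl(\frac1{q-p}-\frac1{q+p'}\Bigr).
\end{equation}
Then the nonzero extremals of \eqref{eq:CKN} are exactly the functions
\begin{equation}\label{eq:bubble}
c\,\bigl(1+b\,|x|^{\Lambda(q-p)/(p-1)}\bigr)^{-p/(q-p)},\qquad c\ne0,\quad b>0 .
\end{equation}
\end{theorem}

When \eqref{eq:FS} fails the extremals are not radial, by Felli and Schneider \cite{FS} for $p=2$ and by Caldiroli and Musina \cite{CM} in general. The case $p=2$ of Theorem~\ref{thm:B} is due to Dolbeault, Esteban and Loss \cite{DEL}, and the case $N=2$ is treated in \cite{McG}. For $p\neq2$ and $N\ge3$, the results known to us cover smaller ranges \cite{ABCMP,CC}. The passage from isoperimetry to \eqref{eq:CKN} is the one used in \cite{ABCMP}.

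\subsection*{Sectors and the plane}

Let $n>2$ be real. Give the flat sector $\Sigma_\omega=\{r>0,\ 0<\vartheta<\omega\}$ the density $r^{n-2}$ for both area and perimeter; the two bounding rays do not count towards the perimeter. D\'iaz, Harman, Howe and Thompson \cite{DHHT} showed that, as $\omega$ grows, the isoperimetric curves are first circular arcs, then \emph{undularies} (half-periods of oscillating radial graphs), and finally semicircles through the vertex. They conjectured that the transitions occur at
\[
\omega_1=\frac{\pi}{\sqrt{n-1}},\qquad \omega_2=\frac{\pi n}{2(n-1)} .
\]

\begin{theorem}[Sectors with density]\label{thm:C}
Up to dilations and the reflection of the sector, $\Sigma_\omega$ has exactly one isoperimetric region. It is bounded by
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item a circular arc centred at the vertex, if $\omega\le\omega_1$;
\item an undulary, if $\omega_1<\omega<\omega_2$;
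\item a semicircle through the vertex, centred on a bounding ray, if $\omega\ge\omega_2$.
\end{enumerate}
\end{theorem}

Part (i) is equivalent to the theorem of \cite{McG}, and our proof is independent of it. The value of $\omega_2$ and the uniqueness in (ii) are the new assertions. They also solve the planar problem for all exponents in \eqref{eq:range}.

\begin{corollary}\label{cor:plane}
Let $N=2$ and assume \eqref{eq:range}. The isoperimetric set is unique up to rotations and dilations. It is a centred disc if and only if \eqref{eq:stable} holds, and its boundary passes through the origin if and only if $2(k+1)(l+1-k)\ge l+2$.
\end{corollary}

For $N\ge3$ we do not classify the minimizers when \eqref{eq:stable} fails; the case $k=l$ is solved in \cite{BBCLT}. Nor do we treat critical points which are not minimizers.

Sections~\ref{sec:setting} and~\ref{sec:reduction} reduce the problem to profile curves in a strip. Section~\ref{sec:lyapunov} contains the weighted identity and the Lyapunov function, and Section~\ref{sec:planar} deals with the planar case. Section~\ref{sec:proofs} returns to $\R^N$.

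\section{The equivariant setting}\label{sec:setting}

Fix a real number $m\ge1$. Let $J_m$ be the interval $(0,\pi)$ with the probability density $\rho(\varphi)=c_m\sin^{m-1}\varphi$, and put
\[
F(\varphi)=\int_0^\varphi\rho,\qquad I=\rho\circ F^{-1}\ \text{ on }(0,1),\qquad I(0)=I(1)=0 .
\]
For integer $m$, the function $\rho$ is the normalized orbit volume of $O(m)$ acting on $\Sph^m$.

By a \emph{fibre of type $m$} we mean a Riemannian manifold $M$ with a smooth positive probability density, in which every set of measure $v$ has perimeter at least $I(v)$. The interval $J_m$ is one, because half-intervals are isoperimetric for a log-concave density \cite{Bobkov}. So are $\Sph^m$ and, by the L\'evy--Gromov inequality, the manifolds of Corollary~\ref{cor:Ricci}.

Let $\alpha,\beta$ satisfy
\begin{equation}\label{eq:H1}
0<\alpha<\beta<\frac{m+1}{m}\,\alpha,
\end{equation}
and write $a=\beta-\alpha$ and $\gamma=\alpha/\beta$. On the product $\R\times M$, with coordinate $t$ on the first factor, set
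\[
V(E)=\int_Ee^{\beta t},\qquad P(E)=\int_{\partial^*E}e^{\alpha t},
\]
both integrals including the density of $M$. The quotient $P/V^\gamma$ is invariant under translations in $t$. A \emph{minimizer} is a set with $0<V<\infty$ which minimizes this quotient. The half-cylinders $\{t<t_0\}$ satisfy $P=(\beta V)^\gamma$.

For $M=\Sph^{N-1}$ and $t=\log|x|$ we recover $V_l$ and $P_k$, up to the factor $|\Sph^{N-1}|$, with
\begin{equation}\label{eq:dictionary}
m=N-1,\qquad\alpha=k+N-1,\qquad\beta=l+N .
\end{equation}
Then \eqref{eq:range} is \eqref{eq:H1}, condition \eqref{eq:stable} reads $a\alpha\le m$, and half-cylinders are centred balls.

We need a standard symmetrization; compare \cite{Ros}.

\begin{lemma}\label{lem:symm}
Let $M$ be a fibre of type $m$, and let $E\subset\R\times M$ have finite $P$ and $V$. Let $v(t)$ be the measure of the slice of $E$ at height $t$, and put
\[
E^*=\{(t,\varphi):F(\varphi)<v(t)\}\subset\R\times J_m .
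\]
Then $v\in BV_{\rm loc}(\R)$, $V(E^*)=V(E)=\int e^{\beta t}v\,dt$, and
\[
P(E)\ge P(E^*)=\mathcal P(v):=\int e^{\alpha t}\sqrt{I(v)^2+\dot v^2}\,dt+\int e^{\alpha t}\,|D^sv| ,
\]
where $Dv=\dot v\,dt+D^sv$ is the Lebesgue decomposition.
\end{lemma}

\begin{proof}
Let $(\nu_t,\nu_M)$ be the outer unit normal of $E$. For every Borel set $B\subset\R$,
\[
|Dv|(B)\le\int_{\partial^*E\cap(B\times M)}|\nu_t|,\qquad
\int_BI(v)\,dt\le\int_{\partial^*E\cap(B\times M)}|\nu_M| .
\]
The first inequality holds because $Dv$ is the projection of the measure $D_t\mathbf 1_E$. The second follows from the coarea formula on $\partial^*E$ and the isoperimetric inequality in $M$. Hence
\[
\int e^{\alpha t}\bigl(\xi\,|Dv|+\eta\,I(v)\,dt\bigr)\le P(E)
\]
for all Borel functions $\xi,\eta\ge0$ of $t$ with $\xi^2+\eta^2\le1$. The supremum of the left-hand side is $\mathcal P(v)$.

In the coordinate $y=F(\varphi)$, the set $E^*$ is the subgraph of $v$, and $\rho\sqrt{dt^2+d\varphi^2}=\sqrt{I(y)^2dt^2+dy^2}$. This gives $P(E^*)=\mathcal P(v)$.
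\end{proof}

For $m=1$, reflection doubles a set of $\R\times J_1$ to a set of $\R\times\Sph^1$ with the same $P$ and $V$. By the lemma the two problems have the same infimum, and the double of a minimizer is a minimizer.

\section{Reduction to profile curves}\label{sec:reduction}

\begin{proposition}\label{prop:exist}
Assume \eqref{eq:H1}. The infimum $C_*$ of $P/V^\gamma$ on $\R\times J_m$ is positive, and it is attained by a set with $E=E^*$. For every minimizer, $v$ vanishes for all large $t$.
\end{proposition}

\begin{proof}
Let $E=E^*$ have $V=1$ and perimeter $P<\infty$. Finiteness of the volume gives $v(t)\le|Dv|([t,\infty))$ almost everywhere. Therefore
\[
e^{\alpha t}v\le P,\qquad\alpha\int e^{\alpha t}v\,dt\le P .
\]
Since $v^{1-1/m}\le C(I(v)+v)$ for $0<v\le1$, we also have $\int_{\{v>0\}}e^{\alpha t}v^{1-1/m}dt\le CP$. Using $v^{1/m}\le(Pe^{-\alpha t})^{1/m}$ and $a<\alpha/m$, we obtain
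\[
\int_T^\infty e^{\beta t}v\,dt\le CP^{1+1/m}e^{-(\alpha/m-a)T},\qquad
\int_{-\infty}^Te^{\beta t}v\,dt\le\frac{e^{\beta T}}\beta .
\]
The choice $e^{\beta T}=\beta/2$ shows that $C_*>0$. The same bounds show that a minimizing sequence with $V=1$ loses no volume at either end. The corresponding functions $v$ are bounded in $BV_{\rm loc}$, so compactness and lower semicontinuity give a minimizer.

Now let $E$ be a minimizer with $V=1$, and put $\mu(T)=V(E\cap\{t>T\})$. Apply $P\ge C_*V^\gamma$ to the two pieces cut off by $\{t=T\}$. For almost every $T$ this gives
\[
C_*+2e^{\alpha T}v(T)\ge C_*\bigl((1-\mu)^\gamma+\mu^\gamma\bigr)\ge C_*(1-\mu+\mu^\gamma).
\]
For large $T$ it follows that $-\mu'=e^{\beta T}v\ge\frac14C_*e^{aT}\mu^\gamma$. As $\gamma<1$, the function $\mu$ reaches zero at a finite $T$.
\end{proof}

The densities are smooth and positive on the surfaces $\R\times J_m$ and $\R\times\Sph^1$. By the regularity theory for isoperimetric boundaries \cite{Morgan}, the boundary of a minimizer in either surface is a smooth properly embedded curve.

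Write the outer normal as $(\cos\theta,\sin\theta)$ in the coordinates $(t,\varphi)$, and let a prime denote differentiation with respect to Euclidean arc length $s$. The first variation of $P-C_*V^\gamma$ vanishes, so every component satisfies
\begin{equation}\label{eq:profile}
\begin{gathered}
t'=-\sin\theta,\qquad\varphi'=\cos\theta,\\
\theta'+(m-1)\sin\theta\cot\varphi+\alpha\cos\theta=\lambda e^{at},
\qquad\lambda=\gamma P/V>0 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:monotone}
Let $E=E^*$ be a minimizer, and let $\Gamma$ be a component of its boundary in the open strip. Either $\Gamma$ is the segment $\{t=t_0\}$ with $\lambda e^{at_0}=\alpha$, or $0<\theta<\pi$ along $\Gamma$. In the second case $t$ decreases strictly from some $t_+<\infty$ to some $t_-\ge-\infty$, and $\sin\varphi\to0$ at each end at which $t$ has a finite limit.
\end{lemma}

\begin{proof}
Since $\mathbf 1_E$ is nonincreasing in $\varphi$, we have $\sin\theta\ge0$. At a zero of $\sin\theta$ we therefore have $\theta'=0$. Then \eqref{eq:profile} gives $\alpha\cos\theta=\lambda e^{at}$, so that $\cos\theta=1$, and $\Gamma$ is the segment by uniqueness for \eqref{eq:profile}. If $\sin\theta$ has no zero, then $\Gamma$ is a graph over an interval $(t_-,t_+)$, and $t_+<\infty$ by Proposition~\ref{prop:exist}. The last assertion holds because $\Gamma$ is closed in the open strip.
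\end{proof}

\section{A weighted identity and a Lyapunov function}\label{sec:lyapunov}

The aim of this section is the following result, in which $m$ need not be an integer.

\begin{theorem}\label{thm:cylinder}
Let $m>1$, let $M$ be a fibre of type $m$, and assume \eqref{eq:H1} and $a\alpha\le m$. Then $P(E)\ge(\beta V(E))^\gamma$ for every $E\subset\R\times M$ of finite positive volume, with equality only for half-cylinders.
\end{theorem}

Until the proof of the theorem we work at the threshold $\alpha=m/a$. There \eqref{eq:H1} means $a<1$, so that
\[
\delta=\frac1a-a>0 .
\]
Along a solution of \eqref{eq:profile} define
\[
h=\frac{\lambda e^{at}-\alpha\cos\theta}{m},\qquad w=h-\sin\theta\cot\varphi .
\]
For integer $m$, the function $h$ is the mean curvature of the corresponding hypersurface of $\R\times\Sph^m$, and $w$ measures how far it is from being umbilical. Indeed, \eqref{eq:profile} gives
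\begin{equation}\label{eq:theta}
\theta'=h+(m-1)w,\qquad\theta'-\sin\theta\cot\varphi=mw .
\end{equation}
A comparison of these two principal curvatures is also central in \cite{Chambers,BBCLT}.

\begin{lemma}[A weighted identity]\label{lem:weighted}
We have
\begin{align}
h'&=\sin\theta\Bigl(\delta h+\frac{m-1}aw-\cos\theta\Bigr),\label{eq:h}\\
w'&=\sin\theta\Bigl(\delta h+\frac{m-1}aw\Bigr)-mw\cos\theta\cot\varphi .\label{eq:w}
\end{align}
Consequently $W=e^{(m-1)t/a}\,w\sin^m\varphi$ satisfies
\begin{equation}\label{eq:W}
W'=\delta\,e^{(m-1)t/a}\,h\sin\theta\,\sin^m\varphi .
\end{equation}
\end{lemma}

\begin{proof}
Since $\alpha/m=1/a$, we have $\lambda e^{at}/m=h+a^{-1}\cos\theta$. Therefore
\[
h'=\sin\theta\,(-ah-\cos\theta+\theta'/a),
\]
which is \eqref{eq:h} by \eqref{eq:theta}. Next,
\[
(\sin\theta\cot\varphi)'=\cos\theta\cot\varphi\,(\theta'-\sin\theta\cot\varphi)-\sin\theta\cos\theta
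=mw\cos\theta\cot\varphi-\sin\theta\cos\theta .
\]
When we subtract this from \eqref{eq:h} the terms $\sin\theta\cos\theta$ cancel, and we get \eqref{eq:w}. Identity \eqref{eq:W} follows from \eqref{eq:w} and $t'=-\sin\theta$.
\end{proof}

The cancellation is the point at which the threshold enters. In the limiting case $a=1$, the function $W$ is the first integral of the Delaunay hypersurfaces.

The next identity is of the type used in Obata-like rigidity arguments \cite{BVV,DEL}. For $0<\theta<\pi$ put
\[
G(\theta)=\sin^{1-m}\theta\int_0^\theta\sin^{m+1}\psi\,d\psi>0,
\qquad\text{so that}\qquad
\frac{dG}{d\theta}=\sin^2\theta-(m-1)G\cot\theta .
\]

\begin{lemma}[A Lyapunov function]\label{lem:Lyap}
Where $0<\theta<\pi$, the function
\[
\mathcal L=e^{(m-1)at}\rho(\varphi)\bigl(w\sin\theta-\delta\,G(\theta)\bigr)
\]
satisfies
\begin{equation}\label{eq:L}
\mathcal L'=e^{(m-1)at}\rho\,\Bigl[mw^2\cos\theta+m(m-1)\delta\,wG\cot\theta+(m-1)a\delta\,G\sin\theta\Bigr].
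\end{equation}
\end{lemma}

\begin{proof}
Note that $\rho'/\rho=(m-1)\cos\theta\cot\varphi=(m-1)(h-w)\cot\theta$. Using the first form together with \eqref{eq:w} and \eqref{eq:theta},
\begin{align*}
\rho^{-1}(\rho\,w\sin\theta)'&=w\cos\theta\,(\theta'-\sin\theta\cot\varphi)+\sin^2\theta\Bigl(\delta h+\frac{m-1}aw\Bigr)\\
&=mw^2\cos\theta+\sin^2\theta\Bigl(\delta h+\frac{m-1}aw\Bigr).
\end{align*}
Using the second form,
\begin{align*}
\rho^{-1}(\rho\,G)'&=\bigl(\sin^2\theta-(m-1)G\cot\theta\bigr)\bigl(h+(m-1)w\bigr)+(m-1)(h-w)G\cot\theta\\
&=\sin^2\theta\,\bigl(h+(m-1)w\bigr)-m(m-1)wG\cot\theta .
\end{align*}
Since $1/a-\delta=a$, these two identities give
\[
\rho^{-1}\bigl(\rho\,(w\sin\theta-\delta G)\bigr)'=mw^2\cos\theta+(m-1)a\,w\sin^2\theta+m(m-1)\delta\,wG\cot\theta .
\]
Differentiating the exponential factor adds $-(m-1)a\sin\theta\,(w\sin\theta-\delta G)$, and \eqref{eq:L} follows.
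\end{proof}

\begin{proposition}\label{prop:rigid}
If $m>1$ and $a\alpha=m$, the second case of Lemma~\ref{lem:monotone} does not occur.
\end{proposition}

\begin{proof}
Suppose that it does. Since $t<t_+$, the function $h$ is bounded, and so
\[
|W|\le Ce^{(m-1)t/a}\sin^{m-1}\varphi .
\]
At each end of $\Gamma$ either $\sin\varphi\to0$ or $t\to-\infty$. As $m>1$, it follows that $W\to0$ and $e^{(m-1)at}\rho\to0$ at both ends.

\emph{Step 1: $w>0$.} Otherwise $W$ attains a nonpositive minimum at a point of $\Gamma$. There $w\le0$, and $h=0$ by \eqref{eq:W}. Thus $\cos\theta=\lambda e^{at}/\alpha>0$, and \eqref{eq:h} gives $h'<0$. By \eqref{eq:W} we get $W''<0$, which is impossible at a minimum.

\emph{Step 2: $\theta<\pi/2$.} Wherever $\cos\theta\le0$ we have $h>0$, and hence $\theta'>0$ by \eqref{eq:theta} and Step~1. So if $\theta\ge\pi/2$ at one point, then $\theta\ge\pi/2$ and $h>0$ at all later points. The positive function $W$ then increases from that point on, contradicting $W\to0$.

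\emph{Step 3: $w$ is bounded near the final end.} By Step~2, $\varphi$ is increasing. Fix a parameter value $s_*$. For $s_*\le s\le\tilde s$ we have $\sin\varphi(\tilde s)\le\sin\varphi(s)/\sin\varphi(s_*)$. Integrate \eqref{eq:W} from $s$ to the final end, using $\sin\theta\,ds=-dt$. This gives
\[
W(s)\le C\sin^m\varphi(s)\int_{-\infty}^{t(s)}e^{(m-1)\tau/a}\,d\tau ,
\]
that is, $0<w(s)\le C'$ for $s\ge s_*$.

\emph{Step 4: conclusion.} By Steps 1 and 2 all three terms in \eqref{eq:L} are positive, so $\mathcal L$ is strictly increasing. The function $G$ is bounded on $(0,\pi/2)$. At the initial end, $w>0$ therefore gives $\liminf\mathcal L\ge0$. At the final end, Step~3 gives $\mathcal L\to0$. This is a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:cylinder}}]
Let first $a\alpha=m$. By Lemma~\ref{lem:monotone} and Proposition~\ref{prop:rigid}, the boundary of any minimizer with $E=E^*$ is a single segment $\{t=t_0\}$. Having finite volume, the minimizer is a half-cylinder. Since a minimizer exists, we conclude that
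\begin{equation}\label{eq:1d}
\mathcal P(v)\ge\Bigl(\beta\int e^{\beta t}v\,dt\Bigr)^\gamma,
\end{equation}
with equality, for positive volume, only if $v$ is the indicator function of a half-line $(-\infty,t_0)$.

If $a\alpha<m$, put $\kappa=\sqrt{m/(a\alpha)}>1$. The pair $(\kappa\alpha,\kappa\beta)$ satisfies \eqref{eq:H1}, has the same $\gamma$, and lies on the threshold. Apply \eqref{eq:1d} for this pair to $t\mapsto v(\kappa t)$, and change variables. The result is \eqref{eq:1d} for $(\alpha,\beta)$, with $I$ replaced by the smaller function $I/\kappa$. So \eqref{eq:1d} and its equality statement hold whenever $a\alpha\le m$. The theorem now follows from Lemma~\ref{lem:symm}.
\end{proof}

\section{The planar case: conformal geodesics and their period}\label{sec:planar}

With $t=\log r$, the sector $\Sigma_\omega$ becomes the strip $\R\times(0,\omega)$, with perimeter density $e^{(n-1)t}$ and area density $e^{nt}$. After multiplying both coordinates by $\pi/\omega$, this is the case $m=1$ of Section~\ref{sec:setting}, and \eqref{eq:H1} means $n>2$. Thus Section~\ref{sec:reduction} applies.

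We keep the coordinates $(t,\vartheta)$, and we dilate each minimizer so that $P=nV$. Then $\lambda=n-1$, and \eqref{eq:profile} reads
\begin{equation}\label{eq:planar}
r'=-r\sin\theta,\qquad\vartheta'=\cos\theta,\qquad\theta'=(n-1)(r-\cos\theta).
\end{equation}

\subsection{The Clairaut integral}

Differentiation shows that
\begin{equation}\label{eq:eps}
\varepsilon=r^{n-1}\bigl(n\cos\theta-(n-1)r\bigr)\le1
\end{equation}
is constant along solutions. Equivalently,
\[
\cos\theta=c_\varepsilon(r):=\frac{(n-1)r+\varepsilon r^{1-n}}{n}.
\]
The value $\varepsilon=1$ gives the circle $r=1$. The value $\varepsilon=0$ gives the circles $r=\frac n{n-1}\cos(\vartheta-\vartheta_0)$ through the vertex.

For $0<\varepsilon<1$ we have $\cos\theta>0$, and $r$ oscillates between the two simple roots $r_-<r_+$ of $c_\varepsilon=1$. An undulary is an arc from $r_+$ to $r_-$. It spans the angle
\[
T(\varepsilon)=\int_{r_-}^{r_+}\frac{c_\varepsilon}{\sqrt{1-c_\varepsilon^2}}\,\frac{dr}r ,
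\]
which depends continuously on $\varepsilon$. After a dilation, \eqref{eq:eps} says that $\cos\theta/(r+r^{1-n})$ is constant. This is Clairaut's relation, so the undularies are, up to dilations, geodesics of the conformal metric
\[
\widetilde g=\frac{dt^2+d\vartheta^2}{(r+r^{1-n})^2}.
\]
For $n=2$ this is a round metric. For $n>2$ we have the following analogue of the theorem of Otsuki used in \cite{MORS}.

\subsection{Monotonicity of the period}

\begin{theorem}\label{thm:period}
For every real $n>2$, the function $T$ is strictly decreasing on $(0,1)$, with $T(0^+)=\omega_2$ and $T(1^-)=\omega_1$.
\end{theorem}

\begin{proof}
For $z>0$ put $\widehat T(z)=\int_0^1T(\varepsilon)\varepsilon^{z-1}d\varepsilon$. In this double integral we replace $\varepsilon$ by $c=c_\varepsilon(r)$, so that $d\varepsilon=nr^{n-1}dc$. We obtain
\begin{align*}
\widehat T(z)&=\int_0^1\frac{c\,dc}{\sqrt{1-c^2}}\int_0^{nc/(n-1)}n\,r^{(n-1)z-1}\bigl(nc-(n-1)r\bigr)^{z-1}dr\\
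&=\frac{n^{nz}}{(n-1)^{(n-1)z}}\,\frac{\Gamma((n-1)z)\,\Gamma(z)}{\Gamma(nz)}\cdot\frac{\sqrt\pi}2\,\frac{\Gamma(\frac{nz+1}2)}{\Gamma(\frac{nz}2+1)} .
\end{align*}
By the duplication formula,
\begin{equation}\label{eq:Mellin}
z\widehat T(z)=\frac{2\pi}n\,\frac{(n/2)^{nz}}{(n-1)^{(n-1)z}}\,\frac{\Gamma((n-1)z)\,\Gamma(z)}{\Gamma(nz/2)^2}.
\end{equation}

We now argue as in the theory of completely monotone ratios of gamma functions; see \cite{KP}. Binet's formula states that
\[
\log\frac{\Gamma(x)}{\sqrt{2\pi}\,x^{x-1/2}e^{-x}}=\int_0^\infty\Bigl(\frac1{e^y-1}-\frac1y+\frac12\Bigr)e^{-xy}\,\frac{dy}y .
\]
Put $b_y(\sigma)=1/(e^{y/\sigma}-1)$. Inserting Binet's formula in \eqref{eq:Mellin} gives
\[
z\widehat T(z)=\omega_1\exp\int_0^\infty e^{-zy}g(y)\,dy,\qquad
g(y)=\frac{b_y(n-1)+b_y(1)-2\,b_y(n/2)}y .
\]
The function $g$ is bounded and integrable. Moreover
\[
\frac{db_y}{d\sigma}=\frac1y\Bigl(\frac{x}{\sinh x}\Bigr)^2,\qquad x=\frac y{2\sigma},
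\]
which is strictly increasing in $\sigma$. So $b_y$ is strictly convex, and $g>0$ because $n-1\ne1$.

Let $H=\sum_{j\ge1}g^{*j}/j!$, where $*$ denotes convolution on $(0,\infty)$. Then $H$ is positive and integrable, and
\[
\int_0^\infty T(e^{-y})e^{-zy}dy=\widehat T(z)=\frac{\omega_1}z\Bigl(1+\int_0^\infty e^{-zy}H(y)\,dy\Bigr).
\]
By uniqueness of the Laplace transform, $T(e^{-y})=\omega_1\bigl(1+\int_0^yH\bigr)$. This proves the monotonicity and gives $T(1^-)=\omega_1$. Finally, $T(0^+)=\lim_{z\to0}z\widehat T(z)=\omega_2$ by \eqref{eq:Mellin}.
\end{proof}

\subsection{The isoperimetric regions}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:C}}]
Call \emph{candidate} any of the following arcs in the strip, starting orthogonally from $\vartheta=0$ at its largest value of $r$:
\begin{itemize}[leftmargin=2em]
\item the arc $r=1$, for which $\varepsilon=1$;
\item an undulary with $T(\varepsilon)=\omega$;
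\item if $\omega\ge\pi/2$, the semicircle, for which $\varepsilon=0$.
\end{itemize}

\emph{Step 1: the boundary of a minimizer $E=E^*$ contains a candidate.} The double of $E$ has smooth boundary, symmetric in the lines $\vartheta=0$ and $\vartheta=\omega$. By \eqref{eq:planar} the boundary cannot run along these lines, so it meets them only at points where $\sin\theta=0$. The largest value of $t$ on $\overline E$ is attained on $\vartheta=0$, with $\theta=0$. Follow the boundary from this point into the strip.

By Lemma~\ref{lem:monotone}, either this arc is $r=1$, or $\sin\theta>0$ along it in the open strip. In the latter case it leaves the strip exactly at the next zero of $\sin\theta$, if there is one. If $0<\varepsilon<1$, then $\vartheta$ increases, so the arc is an undulary with $T(\varepsilon)=\omega$. If $\varepsilon=0$, it is the semicircle.

Suppose that $\varepsilon<0$. Then $c_\varepsilon$ is increasing and $c_\varepsilon(0^+)=-\infty$, so the arc ends with $\theta=\pi$. There $\vartheta'=-1$, so this endpoint also lies on $\vartheta=0$. Along the arc
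\[
(\theta-\vartheta)'=\theta'-\cos\theta=-\varepsilon r^{1-n}>0,
\]
and hence $0<\vartheta<\theta<\pi$. By \eqref{eq:planar},
\[
(\theta'\sin\vartheta-\sin\theta\cos\vartheta)'=(\theta''+\sin\theta\cos\theta)\sin\vartheta
=(n-2)(\theta'-\cos\theta)\sin\theta\sin\vartheta>0 .
\]
But $\theta'\sin\vartheta-\sin\theta\cos\vartheta$ vanishes at both endpoints. So $\varepsilon<0$ is impossible.

\emph{Step 2: comparison of the candidates.} By \eqref{eq:planar},
\[
(r^{n-1}\sin\theta)'=(n-1)r^{n-1}(r\cos\theta-1).
\]
Integrating along a candidate gives $P=\int r^{n-1}ds=\int r^n\cos\theta\,ds=nV$ for the region which it bounds. The isoperimetric quotient of this region is therefore $n^\gamma P^{1/n}$. By \eqref{eq:eps},
\[
P=n\int r^{n-1}ds-(n-1)\int r^n\cos\theta\,ds=\int\bigl(nr^{n-1}\sin^2\theta+\varepsilon\cos\theta\bigr)ds .
\]
The second term contributes $\varepsilon\omega$. The first is $n\int r^{n-2}\sqrt{1-c_\varepsilon^2}\,dr$, which equals $\int_\varepsilon^1T$ by the substitution used in Theorem~\ref{thm:period}. Thus every candidate has
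\[
P=\Psi(\varepsilon):=\varepsilon\omega+\int_\varepsilon^1T .
\]
Since $\Psi'=\omega-T$, Theorem~\ref{thm:period} shows that $\Psi$ is strictly convex on $[0,1]$. Its minimum point $\varepsilon_*$ is $1$ if $\omega\le\omega_1$, is $T^{-1}(\omega)$ if $\omega_1<\omega<\omega_2$, and is $0$ if $\omega\ge\omega_2$. As $\omega_2>\pi/2$, the value $\varepsilon_*$ always belongs to a candidate.

Let $\varepsilon$ be the parameter of the candidate found in Step~1. Minimality of the quotient $n^\gamma P(E)^{1/n}$ gives
\[
\Psi(\varepsilon)\le P(E)\le\Psi(\varepsilon_*).
\]
Hence $\varepsilon=\varepsilon_*$, and this candidate is the whole boundary of $E$.

\emph{Step 3: uniqueness.} Let $D$ be any minimizer on the doubled strip $\R\times(\R/2\omega\mathbb Z)$, and let $D_0$ be the double of its symmetrization. Both are minimizers, with the same $P$, the same $V$ and the same largest value of $t$. By uniqueness for \eqref{eq:planar}, the component of $\partial D$ through a point where $t$ is largest is a rotation of $\partial D_0$. This component accounts for the whole perimeter, so $D$ is a rotation of $D_0$.

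If $D$ is the double of a region of the sector, then it is symmetric in $\vartheta=0$. Unless $\partial D_0$ is the circle $r=1$, it has a single highest point, and the rotation angle must be $0$ or $\omega$. The theorem follows.
\end{proof}

\section{Proofs of the results in $\R^N$}\label{sec:proofs}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:plane}}]
Use \eqref{eq:dictionary} and multiply both coordinates of $\R\times\Sph^1$ by $a$. We obtain the doubled strip of Section~\ref{sec:planar}, with $\omega=\pi a$ and $n=\beta/a>2$. Uniqueness is Step~3 above. Moreover $\omega\le\omega_1$ means $a\alpha\le1$, and $\omega\ge\omega_2$ means $2a\alpha\ge\beta$.
\end{proof}

For a smooth positive function $f$ on a closed fibre $M$, the set $E_f=\{e^{\alpha t}<f\}$ satisfies
\begin{equation}\label{eq:graph}
P(E_f)=\int_M\sqrt{f^2+\alpha^{-2}|\nabla f|^2},\qquad(\beta V(E_f))^\gamma=\|f\|_{L^{\beta/\alpha}(M)} .
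\end{equation}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:A}}]
Assume \eqref{eq:stable}. Centred balls are the only isoperimetric sets by Theorem~\ref{thm:cylinder} if $N\ge3$, and by Corollary~\ref{cor:plane} if $N=2$.

Conversely, let $Y$ be a first spherical harmonic on $\Sph^m$ with $\|Y\|_{L^2}=1$, and take $f=1+\tau Y$. The two quantities in \eqref{eq:graph} are
\[
1+\frac{m}{2\alpha^2}\,\tau^2+O(\tau^3)\qquad\text{and}\qquad1+\frac{a}{2\alpha}\,\tau^2+O(\tau^3).
\]
If $a\alpha>m$, the first is smaller than the second for small $\tau\ne0$. So centred balls are not isoperimetric.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:Ricci}}]
Apply Theorem~\ref{thm:cylinder} to $E_f$ with $\alpha^2=m/(q-1)$ and $\beta=q\alpha$. The expansion above shows that the constant is optimal.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:B}}]
Put $\alpha=\Lambda(1+q/p')$ and $\beta=q\Lambda$, and define $k,l$ by \eqref{eq:dictionary}. Then
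\[
a=\frac{\Lambda(q-p)}p,\qquad a\alpha=\Lambda^2\,\frac{(q-p)(q+p')}{pp'} .
\]
The conditions $p<q$ and $(N-p)q<Np$ are \eqref{eq:range}. Since $pp'=p+p'$, condition \eqref{eq:FS} is \eqref{eq:stable}. The two weights in \eqref{eq:CKN} are $|x|^{pk-(p-1)l}$ and $|x|^l$.

Let $0\le u\in\mathcal D$ and $\mu(y)=V_l(\{u>y\})$. Let $u^*$ be the radial nonincreasing function with the same distribution function $\mu$. The classical rearrangement argument of \cite{Talenti} (see \cite{ABCMP} for these weights) gives
\begin{align*}
\int|x|^{pk-(p-1)l}|\nabla u|^p\,dx&\ge\int_0^{\sup u}\frac{P_k(\{u>y\})^p}{|\mu'(y)|^{p-1}}\,dy\\
&\ge\int_0^{\sup u}\frac{P_k(\{u^*>y\})^p}{|\mu'(y)|^{p-1}}\,dy=\int|x|^{pk-(p-1)l}|\nabla u^*|^p\,dx .
\end{align*}
The first inequality comes from the coarea formula and H\"older's inequality, and the second from Theorem~\ref{thm:A}. If equality holds, then almost every superlevel set of $u$ is a centred ball, so $u=u^*$. The right-hand side of \eqref{eq:CKN} is the same for $u$ and $u^*$.

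For radial functions put $r=|x|^a$ and $n=\beta/a=pq/(q-p)>p$. Up to constant factors, the two integrals in \eqref{eq:CKN} become
\[
\int_0^\infty|u_r|^pr^{n-1}dr\qquad\text{and}\qquad\int_0^\infty|u|^qr^{n-1}dr,\qquad q=\frac{np}{n-p}.
\]
By Bliss's theorem \cite{Bliss}, among functions vanishing at infinity the corresponding quotient is minimized exactly by $c(1+br^{p'})^{1-n/p}$. These are the functions \eqref{eq:bubble}, and they belong to $\mathcal D$. Hence they are extremals, and they are the only nonnegative ones.

Finally, if $u$ is any nonzero extremal, then so is $|u|$. Thus $|u|$ is continuous and positive, and the Sobolev function $u$ has constant sign.
\end{proof}

\medskip
\noindent{\em Use of AI.}\quad This paper was written by an AI system. No proof relies on numerical computation.

\end{document}
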